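\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\sms}{\setminus}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\bz}{\mathbf z_0}

\begin{document}

\title[On the oscillation of the Hausdorff dimension]{On the oscillation of the Hausdorff dimension of quadratic polynomial Julia sets at 1/4}
\author{Claude}
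\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 37F45, Secondary 37F35}
\keywords{Hausdorff dimension, Julia set, parabolic implosion}

\begin{abstract}
Write $d(\ve)$ for the Hausdorff dimension of the Julia set of $z^2+1/4+\ve$. L. Jaksztas found the asymptotics of the derivative of $d$ along every ray landing at $0$ other than $\R^+$. We treat the remaining ray. For $\ve\to0^+$ we prove that $d'(\ve)=\frac\pi2\ve^{-3/2}(H'(-\pi/\sqrt\ve)+o(1))$, where $H$ is periodic, real-analytic and not constant. The dimension has no right-hand limit at $0$, and its derivative oscillates between $-\infty$ and $+\infty$.

For the other rays we prove the monotonicity of the angular coefficient, which Jaksztas observed numerically. It follows that this coefficient vanishes on exactly one symmetric pair of rays.
\end{abstract}

\maketitle

\section{Introduction}

For $\ve\in\C$ let $J_\ve$ be the Julia set of
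$$p_\ve(z)=z^2+1/4+\ve,$$
that is, the boundary of the set of points with bounded orbit. Let $d(\ve)$ be the Hausdorff dimension of $J_\ve$. By \cite{R}, the function $d$ is real-analytic near every hyperbolic parameter. The polynomial $p_0$ has a parabolic fixed point, and we are interested in the behavior of $d$ along rays landing at $0$. We write $h:=d(0)$. It is known that $1<h<3/2$ (see \cite{Zd}, \cite{HZ} and \cite[Section 1]{J}).

On the negative axis, G. Havard and M. Zinsmeister \cite{HZ} showed that $d'(\ve)$ is comparable to $|\ve|^{h-3/2}$. Later, L. Jaksztas \cite{J} dealt with all the rays which reach $0$ through the main cardioid. Denote by $d'_u$ the derivative in the direction $u$, and put
$$\Omega(\vartheta):=\sqrt{\vartheta^2+1}\int_{0}^{\infty} \Big(2-\frac{x\sinh x+\vartheta x\sin\vartheta x}{\cosh x-\cos\vartheta x}\Big)\frac{dx}{(\cosh x-\cos\vartheta x)^{h}}.$$

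\medskip\noindent\textbf{Theorem J.} \emph{There is a constant $A>0$ such that, if $u=e^{i\beta}$ and $0<\beta<2\pi$, then}
$$\lim_{t\to0^+}t^{3/2-h}\,d'_u(tu)=A\,\Omega(\cot(\beta/2)).$$
\emph{The function $\Omega$ is negative on $[-1,1]$.}\medskip

This leaves two questions. The first is the sign of $\Omega$ outside $[-1,1]$. A numerical plot in \cite{J} indicates that $\Omega$ increases on $\R^+$ and has a zero there, but this is left unproved. The second is the direction $\beta=0$, where parabolic implosion occurs. Here A. Douady, P. Sentenac and M. Zinsmeister proved in \cite{DSZ}:

\medskip\noindent\textbf{Theorem DSZ.} \emph{For real $\ve$ we have}
$$h<\liminf_{\ve\to0^+}d(\ve)\le\limsup_{\ve\to0^+}d(\ve)<2.$$

Understanding the oscillations of the dimension near a parabolic parameter is an old project of Douady (see \cite[Section 1]{DGM}). As far as we know, it has not been decided whether the middle inequality is strict. Our main result supplies the missing direction in Theorem J and shows that it is.

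\begin{thm}\label{thm:main}
There exists a non-constant real-analytic function $H:\R\to(h,2)$ of period $1$ such that, for real $\ve\to0^+$,
\begin{equation}\label{eq:main}
d(\ve)=H\Big(\frac{-\pi}{\sqrt\ve}\Big)+o(1),\qquad
\ve^{3/2}d'(\ve)=\frac\pi2H'\Big(\frac{-\pi}{\sqrt\ve}\Big)+o(1).
\end{equation}
In particular $\liminf_{\ve\to0^+}d(\ve)<\limsup_{\ve\to0^+}d(\ve)$.
\end{thm}

We also answer the first question.

\begin{thm}\label{thm:omega}
We have $\Omega'(\vartheta)>0$ for all $\vartheta>0$, and $\Omega(\vartheta)\to+\infty$ as $\vartheta\to\infty$. The only positive zero $\vartheta_0$ of $\Omega$ satisfies $1<\vartheta_0<\tan\frac{\pi}{4h-2}$.
\end{thm}

Together with Theorem J this gives the following picture.

\begin{cor}
Let $\beta_0=2\arctan\vartheta_0$, and let $u=e^{i\beta}$, $0\le\beta<2\pi$. When $t\to0^+$,
\begin{enumerate}
\item $d'_u(tu)\to-\infty$ if $|\beta-\pi|<\beta_0$,
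\item $d'_u(tu)\to+\infty$ if $\beta_0<|\beta-\pi|<\pi$,
\item $\liminf d'_u(tu)=-\infty$ and $\limsup d'_u(tu)=+\infty$ if $\beta=0$.
\end{enumerate}
\end{cor}

On the two rays $\beta=\pi\pm\beta_0$ the limit in Theorem J is zero, and we do not determine the next term.

The function $H$ is the zero of the pressure of the Julia--Lavaurs system studied in \cite{DSZ} and \cite{UZ}. Analyticity of the dimension of Julia--Lavaurs sets in the phase is due to M. Urba\'nski and M. Zinsmeister \cite{UZ}. We claim no novelty for the analyticity of $H$ or for the first formula in (\ref{eq:main}), but we prove them in the form we need. The second formula is derived from the first using the harmonic majorants of T. Ransford \cite{Ra}.

The main difficulty is to prove that $H$ is not constant. As in \cite{R} and \cite{JP}, we let the transfer operator act on holomorphic functions of two variables. If $H$ were constant, its Fredholm determinant would vanish for all real phases, and hence for complex ones. We move the phase to the fractal boundary of its domain (Section \ref{sec:complex}). At the cusps of this boundary the operator is singular, and vanishing of the determinant imposes linear conditions on the eigenfunctional (Section \ref{sec:cusps}). These conditions propagate back to real phases, where they are impossible for a conformal measure (Section \ref{sec:measure}). Theorem \ref{thm:omega} is proved in Section \ref{sec:omega}, which is independent of the rest.

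Notation. $\HH$ is the upper half-plane, and $g^*(w):=\ol{g(\ol w)}$. Periodic means of period $1$. The letters $K$ and $c$ denote positive constants which may change from line to line, and $X\asymp Y$ stands for $c\le X/Y\le K$. By the Koebe theorem we mean the usual growth and distortion estimates. These include $|F''/F'|\le K/\im w$ for $F$ univalent on $\HH$, and $|F'/F|\le2/\im w$ if moreover $F$ has no zeros.

\section{Fatou coordinates}\label{sec:fatou}

A translation conjugates $p_\ve$ to $q_\ve(z)=z+z^2+\ve$. Put $f=q_0$ and $\iota(z)=-1-z$, so that $q_\ve\circ\iota=q_\ve$. The Julia set $\mc J$ of $f$ is a Jordan curve, which bounds the parabolic basin $\mc B$.

Let $\Phi:\mc B\to\C$ be the attracting Fatou coordinate with $\Phi(-1/2)=0$, and let $\Psi:\C\to\C$ be the repelling parametrization. Thus $\Phi\circ f=\Phi+1$ and $f(\Psi(w))=\Psi(w+1)$. Both maps commute with complex conjugation. The map $\Psi$ sends $\R$ increasingly onto $\R^+$. It is univalent on a left half-plane, where $\Psi(w)\sim-1/w$ and $\Psi'(w)\sim w^{-2}$. We use the following standard facts (see \cite{D}, \cite{Sh}, \cite{LY}).

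\begin{itemize}
\item[(F1)] (Lavaurs' theorem.) One can normalize $\Psi$ so that the following holds. If $\ve\to0$ and $N\to\infty$ along sequences with $N-\pi/\sqrt\ve\to\si\in\C$, then $q_\ve^N\to\Psi(\Phi+\si)$ locally uniformly on $\mc B$.
\item[(F2)] The set $\Psi^{-1}(\mc J)$ consists of two disjoint periodic simple curves. They bound a topological strip $\Sigma=\Psi^{-1}(\C\sms\ol{\mc B})\supset\R$. The set $\Psi^{-1}(\mc B)$ consists of the domain $W^+$ above $\Sigma$ and its mirror image $W^-$.
\item[(F3)] The map $\Psi$ is a covering over $S:=\C\sms[-1/4,\infty)$. The horn map $\mc E:=\Phi\circ\Psi:W^\pm\to\C$ is a branched covering with simple critical points, and its set of critical values is $\Z$. We have $\mc E(w+1)=\mc E(w)+1$, and $\mc E(w)=w-c_0+O(e^{-2\pi\im w})$ as $\im w\to+\infty$, for some $c_0\in\C$.
\end{itemize}

The curves $\partial\Sigma$ are locally conformal images of arcs of $\mc J$. Hence each of their subarcs has dimension $h>1$, and is not rectifiable. Put
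$$y_0:=\min\{\im w:w\in\partial W^+\}>0,$$
and fix $\si_*\in\partial W^+$ with $\im\si_*=y_0$ and $0\le\re\si_*<1$.

A holomorphic map $\gamma:\HH\to W^\pm$ will be called a \emph{branch} if $\mc E(\gamma(w))-w$ is an integer. Let $E$ be the branch with $E(w)=w+c_0+O(e^{-2\pi\im w})$. It commutes with translation by $1$. The map $\la:=\Psi\circ E$ continues the inverse of the restriction of $\Phi$ to an attracting petal. So $\la(w)\sim-1/w$ as $\im w\to\infty$, and
\begin{equation}\label{eq:la}
|\la'(w)|\asymp|w|^{-2}\quad\textrm{for }\im w\ge1.
\end{equation}
Since $\Phi$ is real on $\mc B\cap\R$, both $\la(w)$ and $f(\la(w))=\la(w+1)$ lie in $\HH$. Therefore $\re\la>-1/2$, and
$$\iota\la(\HH)\subset Q:=\{z:\re z\le-1/2,\ |z+1/2|\le2\}.$$
Note that $Q$ is a compact subset of $S$.

Take all inverse branches of $\Psi$ on $S$, and add to each an integer so that the resulting map $\psi$ satisfies $0\le\re\psi(-1)<1$. Let $\mc I$ be the family of these maps, and put $\gamma_\psi:=\psi\circ\iota\circ\la$.

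\begin{lem}\label{lem:list}
Every branch occurs exactly once among the maps
$$E+n,\qquad\gamma_\psi(\,\cdot+j)+n,\qquad\textrm{where }\psi\in\mc I,\ j,n\in\Z.$$
\end{lem}

\begin{proof}
These maps are branches, because $\Phi\circ\iota=\Phi$. Suppose that $\mc E\circ\gamma=\mathrm{id}$. Then $\Psi(\gamma(w)+j)$ and $\la(w+j)$, $j\in\Z$, are two orbits of $f$ on which $\Phi$ takes the same values. So they agree for large $j$. If they agree for all $j$, then $\gamma=E$. Otherwise, at the last index $j$ where they differ we have $\Psi(\gamma(w)+j)=\iota\la(w+j)$. This determines $j$ and $\psi$.
\end{proof}

\section{Estimates of the branches}\label{sec:est}

\subsection{}
By \cite{FS}, the Assouad dimension of a parabolic Julia set of Hausdorff dimension $h$ is $\max(1,h)$. Thus, for $t>h$ and $r<\rho\le K$, the part of $\partial\Sigma$ in a disc of radius $\rho$ can be covered by $K_t(\rho/r)^t$ discs of radius $r$. Put $r_\psi:=|\psi'(-1)|$.

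\begin{lem}\label{lem:count}
There is $R_0$ such that $|\psi|\le R_0$ on $Q$ for all $\psi\in\mc I$. If $s>h$ and $0\le\kappa<1$, then
$$\sup_{\si\in\ol\Sigma}\ \sum_{\psi\in\mc I}r_\psi^s\dist(\gamma_\psi(i),\si+\Z)^{-\kappa}<\infty.$$
\end{lem}

\begin{proof}
Let $B\subset\iota\la(\HH)$ be a disc centered at $\iota\la(i)$. It lies in the lower half-plane, whereas $f^n(B)\subset\HH$ for $n\ge1$. Hence the sets $\psi(B)+n\subset W^+\cup W^-$ are pairwise disjoint. By the Koebe theorem, $\psi(B)$ contains the disc of radius $cr_\psi$ about $\gamma_\psi(i)$, and $\psi(Q)$ lies within $Kr_\psi$ of $\psi(-1)\in\partial\Sigma$. So $r_\psi\le K$, which gives the first statement.

Fix $t\in(h,s)$. Consider those $\psi$ for which $r_\psi\in[r,2r]$ and the distance in the sum belongs to $[\rho,2\rho]$. There are none unless $r\le K\rho$, and then there are at most $K(\rho/r)^t$. Summing over dyadic $r$ and $\rho\le K$, we get the bound $K\sum_\rho\rho^{s-\kappa}<\infty$.
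\end{proof}

\subsection{}
Let $R_1=4R_0+20$, and
$$D^+:=\{|\re w|<3/4,\ 0<\im w<R_1\},\qquad\tilde D:=\{|\tilde w|<R_1,\ \im\tilde w<-y_0/4\}.$$
We write $w=\xi^2$, where $\xi$ is in the first quadrant if $w\in\HH$. Put $P=\C\sms\{x\in\R:|x|\ge1\}$. By (F3), a branch continues either to a univalent function of $w\in P$, or to a univalent function of $\xi$ on $\{\xi^2\in P\}$. In the second case we call it \emph{singular}. In both cases the values stay in $W^\pm$.

Let $D$ be the $\eta$-neighborhood of $\sqrt{D^+}$. By the Koebe theorem we can fix $\eta>0$ so small that $\ol D\subset\{\xi^2\in P\}$ and all the continuations of the maps $\gamma_\psi(\cdot+j)$ are bounded by $R_0+1$ on $D$. Put
$$\mc D:=\{(\xi,\tilde w)\}=D\times\tilde D,$$
and fix a point $\bz\in\sqrt{D^+}\times\tilde D$.

The continuation of $E$ maps $\ol D$ into $W^+$. So we can fix $y_1\in(y_0,y_0+1)$ such that $\im E\ge y_1+c$ on $\ol D$. By the minimum principle, $\im(E(w)-w)\ge y_1+c$ on $\HH$. For $\si$ in
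$$\mc O:=\{|\re\si|<3,\ |\im\si|<y_1\}$$
put $E_\si=E-\si$ and $\tilde E_\si=E^*-\si$. The first map raises imaginary parts by at least $c$, and the second lowers them by at least $c$. On $\mc D$ we have, for $k\ge1$,
\begin{equation}\label{eq:Ek}
\begin{aligned}
E_\si^k(w)&=k(c_0-\si)+O(1),&\qquad\im E_\si^k(w)&\ge ck,\\
\tilde E_\si^k(\tilde w)&=k(\ol{c_0}-\si)+O(1),&\im\tilde E_\si^k(\tilde w)&\le-ck.
\end{aligned}
\end{equation}

Let $\mc G$ be the family of maps
$$g(w)=\gamma_\psi(E_\si^k(w)+j),\qquad\psi\in\mc I,\ j\in\Z,\ k\ge0.$$
We identify $g$ with its index $(\psi,j,k)$. Its partner is $\tilde g(\tilde w)=\gamma_\psi^*(\tilde E_\si^k(\tilde w)+j)$. Both depend holomorphically on $\si$, and $\tilde g=g^*$ for real $\si$. One of the points $g(w)$, $\tilde g(\tilde w)$ lies in $W^+$. We call it $x_g$, and we call the other one $\tilde x_g\in W^-$.

For $h<s<2$ we define
$$\om_g:=(g'(w)\tilde g'(\tilde w))^{s/2},\qquad\chi_k:=\big((E_\si^k)'(w)(\tilde E_\si^k)'(\tilde w)\big)^{s/2}.$$
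The powers are chosen to be positive for real $\si$ and $\tilde w=\ol w$. The functions $x_g$, $\tilde x_g$ are holomorphic on $\mc D$ and bounded by $R_0+1$. Each of $\om_g$, $\chi_k$ has the form $F$ or (in the singular case) $\xi^{-s/2}F$, with $F$ holomorphic on $\mc D$. By its norm we mean $\sup_{\mc D}|F|$.

Since $E'(w)=1+O(e^{-2\pi\im w})$, the functions $\chi_k$ converge exponentially fast. Their limit $\chi^\si$ is nonzero and holomorphic in $\si\in\mc O$. It is positive for real $\si$ and $\tilde w=\ol w$.

Let $w_{j,k}=j+i(k+1)$. Let $x_g^0$ be that one of $\gamma_\psi(w_{j,k})$ and its conjugate which lies in $W^+$. Put
$$m_g:=r_\psi^s|w_{j,k}|^{-2s},\qquad\delta_g(\si):=\dist(x_g^0,\si+\Z).$$

\begin{lem}\label{lem:koebe}
Uniformly in $g\in\mc G$, $\si\in\mc O$ and $\si'\in\ol\Sigma$:
\begin{enumerate}
\item $\|\om_g\|\asymp|\om_g(\bz)|\asymp m_g$,
\item $|x_g-\si'|\asymp|\tilde x_g-\ol{\si'}|\asymp|x_g^0-\si'|$ on $\mc D$,
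\item if $k\ge1$, the oscillations of $\log(\om_g/\chi_k)$ and of $\log(x_g-\si')$ on $\mc D$ are $O(1/k)$.
\end{enumerate}
\end{lem}

\begin{proof}
The functions $\gamma_\psi-\si'$ and $\gamma_\psi-\ol{\si'}$ are univalent on $\HH$ and have no zeros. By (\ref{eq:la}) we have $|\gamma_\psi'(w_{j,k})|^s\asymp m_g$. Let $k\ge1$. By (\ref{eq:Ek}), each of $E_\si^k(w)$ and $\ol{\tilde E_\si^k(\tilde w)}$ ranges over a set of hyperbolic diameter $O(1/k)$, at bounded hyperbolic distance from $w_{j,k}$. So the Koebe theorem gives all three statements. For $k=0$ we apply it to the univalent continuations described above.
\end{proof}

\begin{lem}\label{lem:sum}
We have $\sum_gm_g<\infty$. The series $\sum_g(k+1)^{-1}m_g\delta_g(\si)^{-s/4}$ converges uniformly on $\ol\Sigma$.
\end{lem}

\begin{proof}
The first statement follows from Lemma \ref{lem:count}, since $s>1$. Fix $\kappa\in(s/4,1/2)$. By H\"older's inequality applied to the tails, it is enough to bound the second series uniformly, with $\kappa$ in place of $s/4$.

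If $F$ is univalent and has no zeros in the unit disc, then the circular means of $|F|^\kappa$ are at most $K|F(0)|^\kappa$ (Prawitz's theorem, see \cite{Du}). We apply this to $F=1/(\gamma_\psi-\si')$, $\si'\in\ol\Sigma$, on the half-plane $\im w>l:=k+1$, with center $2il$. Together with the Koebe theorem this gives
$$\sum_j\frac{|F(w_{j,k})|^\kappa}{|w_{j,k}|^{2s}}\le Kl^{1-2s}\int_\R|F(x+il)|^\kappa\frac{l\,dx}{x^2+l^2}\le Kl^{1-2s+2\kappa}|F(i)|^\kappa.$$
The series $\sum l^{2\kappa-2s}$ converges. The points $x_g^0$ are bounded, so only a bounded number of points $\si'\in(\si+\Z)\cup(\ol\si+\Z)$ are relevant. We conclude by Lemma \ref{lem:count}.
\end{proof}

\section{Thermodynamic formalism}\label{sec:thermo}

Let $\si\in(-3,3)$ and $Y=\{|w|\le R_0+3,\ \im w\ge y_0\}$. For $v\in C(Y)$ put
$$L_{s,\si}v(w):=\sum_{g\in\mc G}|g'(w)|^s\,v(g(w)-\si),$$
with the convention $v(\ol w)=v(w)$. The right-hand side is a continuous periodic function on all of $\HH$.

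We have $y_0<|\im g|\le R_0$ on $\HH$. By the Schwarz lemma, the maps $g-\si$ (followed by conjugation if necessary) contract the hyperbolic metric of $\HH$ by the factor $\theta=1-y_0/R_0$. The weights are summable, and their logarithms are uniformly Lipschitz on $Y$. So the Perron--Frobenius--Ruelle theorem applies (see \cite[Chapter 2]{MU}). It gives a number $\Lambda=\Lambda(s,\si)>0$, a continuous function $v_*>0$ and a probability measure $\nu$ on $Y$ such that
\begin{equation}\label{eq:RPF}
\Lambda^{-n}L_{s,\si}^nv\to\nu(v)\,v_*\quad\textrm{uniformly, for every }v\in C(Y).
\end{equation}
The eigenfunction $v_*$ is periodic. Hence $\Lambda$ is periodic in $\si$, and we extend it to $\si\in\R$. The contraction gives $\Lambda(s+t,\si)\le\theta^t\Lambda(s,\si)$ for $t>0$.

\begin{lem}\label{lem:simple}
Suppose that a Banach space containing the constants is continuously embedded in $C(Y)$, and that $L_{s,\si}$ acts on it compactly. Then $\Lambda$ is an algebraically simple eigenvalue on this space, with spectral projection $v\mapsto\nu(v)v_*$.
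\end{lem}

\begin{proof}
By (\ref{eq:RPF}) for $v=1$, the spectral radius is at least $\Lambda$. So there is an eigenvalue of modulus at least $\Lambda$. By (\ref{eq:RPF}) again, it equals $\Lambda$ and has the stated properties.
\end{proof}

Let $Y_1\Subset\HH$ be a convex open neighborhood of $Y$, and let $\tilde Y_1$ be its mirror image. The formula
\begin{equation}\label{eq:two}
v\mapsto\sum_{g\in\mc G}\om_g\cdot v(x_g-\si,\tilde x_g-\si)
\end{equation}
defines a compact operator on the bounded holomorphic functions of $(w,\tilde w)\in Y_1\times\tilde Y_1$. It depends holomorphically on $(s,\si)$ near real values. For real values it becomes $L_{s,\si}$ on the diagonal $\tilde w=\ol w$, and restriction to the diagonal is injective. By Lemma \ref{lem:simple} and perturbation theory, $\Lambda$ is real-analytic. Moreover $\partial_s\log\Lambda\le\log\theta<0$.

\section{The dimension along the positive axis}\label{sec:limit}

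\begin{prop}\label{prop:limit}
For every $\si\in\R$ there is a unique $H(\si)\in(h,2)$ with $\Lambda(H(\si),\si)=1$. The function $H$ is periodic and real-analytic, and (\ref{eq:main}) holds.
\end{prop}

\begin{proof}
Consider sequences $\ve\to0^+$ and $N\to\infty$ such that $N-\pi/\sqrt\ve\to\si\in[0,1]$ and $d=d(\ve)\to s$. By Theorem DSZ we have $h<s<2$. In Steps 1--4 we prove that $\Lambda(s,\si)=1$. By compactness and Section \ref{sec:thermo}, this gives everything except the formula for $d'$.

{\em Step 1.} Let $a=a_\ve:S\to\HH$ be the inverse branch of $q_\ve$. It maps $\HH$ into $\{\re z>-1/2\}$, and $i\sqrt\ve$ is its attracting fixed point. By Bowen's formula for the hyperbolic map $q_\ve$ and the Koebe theorem, the sums $\sum_{q_\ve^n(x)=z}|(q_\ve^n)'(x)|^{-d}$ are locally bounded above and below on $S$. Their logarithms are locally Lipschitz, uniformly in $n$ and $\ve$.

A limit of their Ces\`aro means is a function $u_\ve>0$ with $u_\ve(\ol z)=u_\ve(z)$ and $u_\ve=|a'|^d(u_\ve\circ a+u_\ve\circ\iota a)$. Iterating, we get
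\begin{equation}\label{eq:ue}
u_\ve(z)=\sum_{n\ge1}|(a^n)'(z)|^d\,u_\ve(\iota a^n(z)).
\end{equation}
If $z$ is in the upper half $Q^+$ of $Q$, then $\iota a^n(z)$ is in the lower half. We normalize $u_\ve(-1)=1$, and assume that $u_\ve\to u>0$ locally uniformly.

{\em Step 2.} Let $\psi_+:S\to\HH$ be the inverse branch of $\Psi$ with $\Psi(\psi_+-n)=a_0^n$. Then $\psi_+\circ\la=E$. By (F1) we have $q_\ve^N(-1/2)\to\Psi(\si)$. So for $j\le N$ the maps $a^j|_\HH$ extend univalently to $S_1=\C\sms(-\infty,\Psi(\si)+1]$. On the real points of $S_1$, the maps $a^N$ converge to the inverse of the increasing map $\Psi(\Phi+\si)|_{(-1/2,0)}$. Vitali's theorem gives $a^N\to\la(\psi_+-\si)$. Hence, for fixed $k\ge0$ and $j\in\Z$,
\begin{equation}\label{eq:lav}
a^{(k+1)N-j}\to\la\big(E_\si^k(\psi_+-\si)+j\big)\quad\textrm{locally uniformly on }S.
\end{equation}

{\em Step 3.} We now control the tails of (\ref{eq:ue}). On compact subsets of $S$ the Koebe theorem gives
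\begin{equation}\label{eq:step}
|(a^n)'(z)|\asymp|a^{n-1}(z)-a^n(z)|=|a^n(z)^2+\ve|.
\end{equation}
Let $B$ be a disc in the interior of $Q^+$, with center $z_0$. The sets $a^n(B)$ are pairwise disjoint, so
$$\sum_n\sup_Q|(a^n)'|^h\le K\sum_n\int_B|(a^n)'|^h\le K\int_{|z|<3}|z^2+\ve|^{h-2}\le K,$$
where the integrals are taken with respect to area. Since $s>h$, it remains to prove the following. If $|(a^n)'(z_0)|\ge c$ for some $n=n(\ve)$, then along a subsequence $n=kN+j$ with fixed integers $k$ and $j$.

Put $z_n=a^n(z_0)$. By the Schwarz lemma, $|z_n-i\sqrt\ve|^2/\im z_n$ does not increase with $n$. By (\ref{eq:lav}) and (\ref{eq:Ek}), its limit for $n=kN$ is $O(1/k)$. Thus $|z_n|\le K/k+o(1)$ for $n\ge kN$, and (\ref{eq:step}) shows that $n/N$ is bounded.

So let $n=kN+j$, with $k$ fixed and $0\le j<N$. The points $z_{kN}$ converge in $\HH$. For a fixed large real $x$, the Koebe theorem on $S_1$ gives $|(a^n)'(z_0)|\asymp a^j(x)-a^{j+1}(x)$. If $l\le j<N-l$, this difference is at most $a^l(x)-a^{N-l}(x)$. The latter tends to $a_0^l(x)-f^l(x')$ for some $x'\in(-1/2,0)$, which is small for large $l$. Hence $\min(j,N-j)$ is bounded, as required.

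{\em Step 4.} We can now pass to the limit in (\ref{eq:ue}). For $z\in Q^+$,
\begin{equation}\label{eq:u}
u(z)=\sum_{n\ge1}|(a_0^n)'(z)|^su(\iota a_0^n(z))+|\psi_+'(z)|^s\,v(\psi_+(z)-\si),
\end{equation}
where
$$v(w):=\sum_{k\ge0}\sum_{j\in\Z}\big|\big(\la(E_\si^k(w)+j)\big)'\big|^s\,u\big(\iota\la(E_\si^k(w)+j)\big).$$
The function $v$ is positive, continuous and periodic on $\HH$. The conjugate identity holds on the lower half of $Q$.

The sum in (\ref{eq:u}) is at most $(1-c)u(z)$. So we may substitute (\ref{eq:u}) into itself indefinitely, and the remainder tends to zero. The resulting terms correspond to the backward orbits of $z$ which change half-plane finitely many times. These are exactly the orbits $\Psi(w-n)$ with $\Psi(w)=z$. Therefore
$$u(z)=\sum_{\psi\in\mc I}|\psi'(z)|^s\,v(\psi(z)-\si),\qquad z\in Q.$$
Inserting this into the definition of $v$, we get $v=L_{s,\si}v$. Hence $\Lambda(s,\si)=1$.

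{\em Step 5.} Put $\tau=-\pi/\sqrt\ve$ and $F(\tau)=1/d(\pi^2/\tau^2)$. By (F1), the critical point escapes for all $\tau$ in a half-strip $\{\re\tau<-K,\ |\im\tau|<y_0/2\}$. So the Julia sets move holomorphically there.

Take the equilibrium state of dimension $d$ at a real point $\tau_0$, and transport it by the motion. Its Lyapunov exponent divided by its entropy is a positive harmonic function of $\tau$. This function majorizes $F$, and at $\tau_0$ it equals $F(\tau_0)\le1$ (cf. \cite{Ra}). Its second derivatives near $\tau_0$ are uniformly bounded, so
$$F(\tau_0+t)\le F(\tau_0)+tF'(\tau_0)+Kt^2\quad\textrm{for real }|t|\le y_0/4.$$
We know that $F-1/H\to0$ as $\tau\to-\infty$. Using both signs of $t$, we get $\limsup|F'-(1/H)'|\le K|t|$ for every small $t$. Thus $F'-(1/H)'\to0$. Since $d\tau/d\ve=\frac\pi2\ve^{-3/2}$, the proof is finished.
\end{proof}

\section{Complex phases}\label{sec:complex}

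It remains to prove that $H$ is not constant. \emph{Until the end of Section \ref{sec:measure} we suppose that $H\equiv s$}, where $h<s<2$.

\subsection{}
We need a space on which (\ref{eq:two}) can be followed up to $\partial\Sigma$. Let $A^2(\mc D)$ be the Bergman space. We identify a pair $(v_0,v_1)\in A^2(\mc D)^2$ with the function
$$v(w,\tilde w)=v_0(\xi,\tilde w)+\xi^{-s/2}v_1(\xi,\tilde w)\quad\textrm{on }D^+\times\tilde D.$$
Since $s/2\notin\Z$, the function determines the pair. Let $\mc H$ be the closed subspace of those $v$ for which $v(w+1,\tilde w+1)=v(w,\tilde w)$ whenever both sides are defined. It contains $1$ and $\chi^\si$.

Let $\varphi$ map a straight strip conformally onto $\Sigma$. It extends homeomorphically to the boundary lines. Let $V$ be the image of a small half-disc centered at $\varphi^{-1}(\si_*)$, and let $I\subset\partial W^+$ be the image of its open diameter. We take $\ol V\subset B(\si_*,r)\subset\mc O$, where $r$ is a sufficiently small constant. The set
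$$\Pi:=\{\si\in\mc O:-y_0/2<\im\si<y_0\}\cup V$$
is a subdomain of $\Sigma$. By the reflection principle, a holomorphic function on $\Pi$ which tends to zero at all points of a subarc of $I$ vanishes identically.

Let $\si\in\Pi\cup\ol V$. Let $x\in W^+$ and $\tilde x\in W^-$ have modulus at most $R_0+1$. Choose $n\in\Z$ with $|\re(x-\si)-n|<2/3$, and for $v\in\mc H$ put
$$v^\si(x,\tilde x):=v_0(\zeta,\tilde x-\si-n)+\zeta^{-s/2}v_1(\zeta,\tilde x-\si-n),\qquad\zeta=(x-\si-n)^{1/2}.$$
The powers are taken with the continuous branch of $\log(x-\si-n)$ on $W^+\times\ol\Sigma$ which is principal for real $\si$.

Let us check that this makes sense. If $|\im\si|<y_0$ or $\si=\si_*$, then $\zeta\in\sqrt{D^+}$. If $\si\in\ol V$, join $\si$ to $\si_*$ within $\ol V$. Along this path $\zeta$ moves by $O(\sqrt r)$. So, for small $r$, all the points $(\zeta,\tilde x-\si-n)$ lie in a fixed compact subset of $\mc D$. If two values of $n$ are allowed, then both formulas continue the same function from $\HH$ across an interval between consecutive integers. Thus they agree.

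For $\si\in\ol V$ we will also use the functional
$$e_\si(v):=v_1(0,\ol\si-\si).$$
Fix an open set $\mc D'\Subset\mc D$ containing the closure of the set of all these points of evaluation, and let $|v|=\sup_{\mc D'}(|v_0|+|v_1|)$. For $T:\mc H\to A^2(\mc D)^2$ let $\|T\|_*$ be the least constant such that $\|Tv\|\le\|T\|_*|v|$. Restriction from a Bergman space to a relatively compact subdomain is of trace class. Hence the trace norm of $T$ is at most $K\|T\|_*$.

We define
$$T_g(\si)v:=\om_g\cdot v^\si(x_g,\tilde x_g),\qquad\mc L_\si:=\sum_{g\in\mc G}T_g(\si).$$
Each $T_g$ is holomorphic on $\Pi$ and continuous on $\ol V$. Lemma \ref{lem:koebe} gives $\|T_g(\si)\|_*\le Km_g\delta_g(\si)^{-s/4}$. Translating $(w,\tilde w)$ by $(1,1)$ only shifts the index $j$. So $\mc L_\si$, $\si\in\Pi$, is a holomorphic family of trace class operators on $\mc H$. For real $\si$, restriction to the diagonal (extended periodically) turns $\mc L_\si$ into $L_{s,\si}$, and Lemma \ref{lem:simple} applies with $\Lambda=1$. Therefore
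\begin{equation}\label{eq:det}
\det(1-\mc L_\si)=0\quad\textrm{for all }\si\in\Pi.
\end{equation}

Recall that $\det(1-L)$ and $\mc A(L):=\det(1-L)(1-L)^{-1}$ extend to entire functions of a trace class operator $L$ (see \cite[Chapter 5]{Si}). The derivative of $\det(1-L)$ in the direction $M$ is $-\tr(\mc A(L)M)$. If the determinant vanishes, then $L\mc A(L)=\mc A(L)$ and $\mc A(L)$ has rank at most one. If $1$ is an algebraically simple eigenvalue, then $\mc A(L)$ is a nonzero multiple of the spectral projection. Finally, write $\chi\otimes e$ for the operator $v\mapsto e(v)\chi$. Then
\begin{equation}\label{eq:rank}
\mc A(L+\chi\otimes e)\chi=\mc A(L)\chi.
\end{equation}
Indeed, this perturbation multiplies the determinant by $1-e((1-L)^{-1}\chi)$, and divides $(1-L)^{-1}\chi$ by the same number. We put
$$\mc A_\si:=\mc A(\mc L_\si),\qquad U^\si:=\mc A_\si\chi^\si.$$

\subsection{}
A priori $\mc L_\si$ may be unbounded near $I$. The next lemma confines this to a term of rank one.

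\begin{lem}\label{lem:split}
On $V$ we have $\mc L_\si=\mc L_\si^0+b(\si)\,\chi^\si\otimes e_\si$, where $b$ is a scalar function and $\mc L_\si^0$ is continuous on $\ol V$ in the trace norm. Consequently $U^\si$ extends continuously to $\ol V$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:koebe} there is $r_0\in(0,1/4)$ such that, if $\delta_g(\si_*)<r_0$, then $|x_g-\si_*-n_g|<1/4$ on $\mc D$ for a fixed integer $n_g$. We may assume that $r<r_0/2$. For such $g$, Lemma \ref{lem:koebe} (2) gives $\tilde x_g-\si-n_g=\ol\si-\si+O(\delta_g(\si))$. Since $s/4<1/2$, we get
$$v^\si(x_g,\tilde x_g)=(x_g-\si-n_g)^{-s/4}e_\si(v)+O(|v|).$$
If moreover $k\ge1$, let $b_g(\si)$ be the value of $(\om_g/\chi_k)(x_g-\si-n_g)^{-s/4}$ at $\bz$. For all other $g$ put $b_g=0$. By Lemma \ref{lem:koebe} (3), in all cases
$$\|T_g(\si)-b_g(\si)\,\chi^\si\otimes e_\si\|_*\le Km_g\big(1+(k+1)^{-1}\delta_g(\si)^{-s/4}\big).$$
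By Lemma \ref{lem:sum}, the sum of these differences converges uniformly on $\ol V$. We take $b=\sum b_g$. The last statement follows from (\ref{eq:rank}).
\end{proof}

\begin{prop}\label{prop:arc}
There is an open subarc $I'\subset I$ on which $e_\si(U^\si)\neq0$. The operators $\mc L_\si$ and $\mc A_\si$ extend continuously to $V\cup I'$, the former in the trace norm.
\end{prop}

\begin{proof}
Put $G(\si,\tilde w):=(U^\si)_1(0,\tilde w)$. This function is holomorphic on $\Pi\times\tilde D$ and continuous on $\ol V\times\tilde D$.

{\em Step 1.} We show that $G\not\equiv0$. Let $\si$ be real. Since $\nu(\chi^\si)>0$, the vector $U^\si$ is a nonzero multiple of the eigenfunction $v\in\mc H$ which is positive on the diagonal. From $v=\mc L_\si v$ we get
$$v_1(0,\tilde w)=\sum_{g\textrm{ singular}}\big(\tfrac12\partial_\xi g(0)\,g^{*\prime}(\tilde w)\big)^{s/2}\,v^\si(x_g,\tilde x_g)\big|_{\xi=0}.$$
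The sum is not empty, because two branches issue from a critical point of $\mc E$ over $0$, and at most one of them is $E$. The series continues holomorphically to the whole lower half-plane. Multiply it by $\tilde w^{s/4}$ and let $\tilde w\to0$. By dominated convergence, the limit is the sum of the numbers $|\frac12\partial_\xi g(0)|^s$ multiplied by values of $v$ on the diagonal. This is positive, so $v_1(0,\cdot)\not\equiv0$.

{\em Step 2.} Suppose that $e_\si(U^\si)=G(\si,\ol\si-\si)$ vanishes on $I$. If all the derivatives $\partial_{\tilde w}^mG(\si,\ol\si-\si)$ vanished on $I$, then $G$ would vanish on $I\times\tilde D$, contrary to Step 1. Take the least $m\ge1$ for which this derivative is nonzero at some $\si_1\in I$.

For $\si\in\ol V$ near $\si_1$, the function $\partial_{\tilde w}^{m-1}G(\si,\cdot)$ has exactly one zero $Z(\si)$ near $\ol{\si_1}-\si_1$. The function $Z$ is continuous, it is holomorphic in $V$, and $Z(\si)=\ol\si-\si$ on $I$. Thus $iZ$ and $Z+2\si$ are real on $I$. By the reflection principle, $Z\circ\varphi$ and $Z\circ\varphi+2\varphi$ continue holomorphically across a boundary interval. Then so does $\varphi$, and $I$ contains a rectifiable arc. This is impossible, so $I'$ exists.

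{\em Step 3.} By (\ref{eq:det}) we have $\mc L_\si U^\si=U^\si$, that is
$$b(\si)\,e_\si(U^\si)\,\chi^\si=U^\si-\mc L_\si^0U^\si.$$
Hence $b$ extends continuously to $V\cup I'$, and the statement follows.
\end{proof}

\section{Cusps}\label{sec:cusps}

\subsection{}
A point $\si_0=\psi(-1)+n\in\partial W^+$, where $\psi\in\mc I$ and $n\in\Z$, will be called a \emph{cusp}. The iterated preimages of $-1$ are dense in $\mc J$, so the cusps are dense in $\partial W^+$. With a cusp we associate the map
$$\Theta(y):=\psi(\iota\Psi(y))+n.$$
It is univalent on a left half-plane. As $y\to\infty$ there, $\Theta(y)\to\si_0$ and $y^2\Theta'(y)$ has a nonzero limit. Real points are mapped into $\Sigma$. We have $\Theta(y)\in W^+$ if and only if $y\in W^+\cup W^-$, and
\begin{equation}\label{eq:deck}
\mc E\circ\Theta-\mc E\ \textrm{ is an integer constant.}
\end{equation}
For fixed $t\in\R$ and large integers $N$ we write $t_N=t-N$ and $B_N=B(t_N,N/2)$. By the Koebe theorem,
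\begin{equation}\label{eq:BN}
\Theta(B_N)\supset B(\Theta(t_N),c/N),\qquad|\Theta(y)-\Theta(t_N)|\asymp N^{-2}|y-t_N|\ \textrm{ on }B_N.
\end{equation}

Let $\hat{\mc G}$ consist of $\mc G$ and the maps $E\circ E_\si^k$, $k\ge0$. For the latter we put $x_g=E(E_\si^k(w))$, $\tilde x_g=E^*(\tilde E_\si^k(\tilde w))$ and $\om_g=\chi_{k+1}$. By a \emph{triple} $(y,\tilde y,\om)$ we mean one of
$$(x_g+n,\ \tilde x_g+n,\ \om_g),\qquad(\tilde x_g+n,\ x_g+n,\ \om_g),\qquad g\in\hat{\mc G},\ n\in\Z.$$
By Lemma \ref{lem:list}, a triple is given by a branch $\gamma$, an integer $k\ge0$, and an ordering of the functions $\gamma(E_\si^k(w))$ and $\gamma^*(\tilde E_\si^k(\tilde w))$. By Lemma \ref{lem:sum} and (\ref{eq:Ek}), for every disc $B$ of radius $1$ we have
\begin{equation}\label{eq:mass}
\sum_{y(\bz)\in B}\|\om\|\le K.
\end{equation}

\begin{lem}\label{lem:bij}
Let $\si_0\in I$ be a cusp. For large $N$ the map
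$$(y,\tilde y,\om)\mapsto\big(\Theta(y),\ \Theta^*(\tilde y),\ (\Theta'(y)\Theta^{*\prime}(\tilde y))^{s/2}\om\big)$$
is a bijection from the triples with $y(\bz)\in B_N$ onto the triples with $y(\bz)\in\Theta(B_N)$. The latter all have the form $(x_g+n,\tilde x_g+n,\om_g)$ with $g\in\mc G$.
\end{lem}

\begin{proof}
Consider the segment joining $E_\si^k(w)$ to $\ol{\tilde E_\si^k(\tilde w)}$. On it $\re\gamma$ has bounded oscillation. For $\gamma=E+n$ this follows from (\ref{eq:Ek}), and the images of the other branches have bounded diameter. So, if $y(\bz)\in B_N$, then $\Theta\circ\gamma$ (or $\Theta^*\circ\gamma$, for the other ordering) is defined along this segment. By (\ref{eq:deck}) and (F3) it continues to a branch, which gives the new triple. Applying $\Theta^{-1}$ to the germ at $\bz$, we see in the same way that each triple with $y(\bz)\in\Theta(B_N)$ arises exactly once. Finally $\Theta(B_N)\subset\{0<\im y<y_1\}$, which gives the last statement.
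\end{proof}

\subsection{}
For $n\ge1$ we define
$$\phi_n^\si:=\sum_{g\in\hat{\mc G}}\om_g\,e^{2\pi inx_g}\in\mc H.$$
By (\ref{eq:Ek}) and Lemma \ref{lem:sum}, this is a holomorphic function of $\si\in\mc O$. We will use the classical formula, valid for $p>1$ and $n\ge1$,
\begin{equation}\label{eq:fourier}
\int_\R\frac{e^{2\pi int}}{(y-t)^p}\,dt=
\begin{cases}c_{n,p}\,e^{2\pi iny}&\textrm{if }\im y>0,\\0&\textrm{if }\im y<0,\end{cases}
\qquad c_{n,p}\neq0.
\end{equation}

\begin{prop}\label{prop:vanish}
For every $\si\in\Pi$ and $n\ge1$ we have $\mc A_\si\phi_n^\si=0$.
\end{prop}

\begin{proof}
Fix a cusp $\si_0\in I'$ and $t\in\R$. We differentiate (\ref{eq:det}) six times at the point $\si=\Theta(t_N)\in V$, and let $N\to\infty$. Put $p=6+s/4$ and $\delta_g=\delta_g(\si)$.

{\em Step 1.} The parameter enters $T_g$ in two ways: through $v^\si$, and through $(x_g,\tilde x_g,\om_g)$. Treat these as independent variables. A derivative in the first costs a factor $K/\delta_g$. Lemma \ref{lem:koebe} is uniform in the second over $\mc O$, so by Cauchy's estimate a derivative in the second costs only a constant. Hence
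\begin{equation}\label{eq:der}
\|T_g^{(l)}(\si)\|_*\le Km_g\delta_g^{-s/4-l},\qquad l\le6.
\end{equation}

Call $g$ \emph{near} if $x_g(\bz)-n_g\in\Theta(B_N)$ for an integer $n_g$, and \emph{far} otherwise. For near $g$, the largest term arises when all the derivatives fall on $\zeta^{-s/2}$. So, with $C=\prod_{l=0}^5(l+s/4)$,
\begin{equation}\label{eq:top}
\big\|T_g^{(6)}(\si)-C\,\om_g(x_g-\si-n_g)^{-p}\otimes e_\si\big\|_*\le Km_g\delta_g^{1/2-p}.
\end{equation}

{\em Step 2.} For far $g$ we have $\delta_g\ge c/N$ by (\ref{eq:BN}). So they contribute $O(N^{s/4+l})$ to $\mc L_\si^{(l)}$.

By Lemma \ref{lem:bij}, the near $g$ correspond to the triples $(y,\tilde y,\om)$ with $y(\bz)\in B_N$. For these triples $|\tilde y|\asymp N$ by (\ref{eq:Ek}). Thus
$$m_g\asymp N^{-2s}\|\om\|,\qquad\delta_g\asymp N^{-2}|y(\bz)-t_N|.$$
By (\ref{eq:der}), their contribution is at most
$$KN^{2l-3s/2}\sum_{y(\bz)\in B_N}\|\om\|\,|y(\bz)-t_N|^{-s/4-l}.$$
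We have $|\im y|>y_0$. So (\ref{eq:mass}) shows that the last sum is bounded for $l\ge2$, and is $O(N^{1-s/4})$ for $l=1$. Since $1<s<2$, we obtain
\begin{equation}\label{eq:size}
N^{-2l}\|\mc L_\si^{(l)}\|_*\le K\big(N^{-l/2}+N^{-3s/2}\big),\qquad1\le l\le6.
\end{equation}

{\em Step 3.} Put $\Delta_N=|\Theta'(-N)|^{s-p}\asymp N^{12-3s/2}$. The far terms of $\mc L_\si^{(6)}$ and the errors in (\ref{eq:top}) add up to $o(\Delta_N)$.

Write the triples corresponding to near $g$ in the form $(y-N,\tilde y-N,\om)$. Locally uniformly we have
$$|\Theta'(-N)|^{-s}\big(\Theta'(y-N)\Theta^{*\prime}(\tilde y-N)\big)^{s/2}\to1,\qquad\frac{\Theta(y-N)-\Theta(t-N)}{\Theta'(-N)}\to y-t.$$
The sets $W^\pm\times\R$ are connected. So, along a subsequence independent of $t$,
$$|\Theta'(-N)|^p\big(\Theta(y-N)-\Theta(t-N)\big)^{-p}\to c_\pm(y-t)^{-p}\quad\textrm{on }W^\pm\times\R,$$
where $c_\pm$ are constants of modulus one. By (\ref{eq:mass}) and dominated convergence,
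\begin{equation}\label{eq:lim6}
\Delta_N^{-1}\mc L_\si^{(6)}\to C\,\Xi_t\otimes e_{\si_0},\qquad\Xi_t:=\sum c_\pm\,\om\,(y-t)^{-p}\in\mc H,
\end{equation}
in the trace norm. The sum is over all triples at the parameter $\si_0$, and the sign is that of $\im y$.

{\em Step 4.} By Proposition \ref{prop:arc} we have $\mc L_\si\to\mc L_{\si_0}$. So the derivatives of the map $L\mapsto\det(1-L)$ at $\mc L_\si$ stay bounded. The chain rule applied to (\ref{eq:det}) gives
$$|\tr(\mc A_\si\mc L_\si^{(6)})|\le K\sum\|\mc L_\si^{(l_1)}\|_*\cdots\|\mc L_\si^{(l_m)}\|_*,$$
where the sum is over $l_1+\dots+l_m=6$ with $m\ge2$ and $l_i\ge1$. By (\ref{eq:size}), the right-hand side is at most $KN^{12}(N^{-3}+N^{-3s/2-1/2})$. This is $o(\Delta_N)$, because $s<2$. Thus (\ref{eq:lim6}) gives
$$e_{\si_0}(\mc A_{\si_0}\Xi_t)=0\quad\textrm{for all }t\in\R.$$

Multiply by $e^{2\pi int}$ and integrate over $[0,1]$. By (\ref{eq:fourier}) we get $e_{\si_0}(\mc A_{\si_0}\phi_n^{\si_0})=0$. The range of $\mc A_{\si_0}$ is spanned by $U^{\si_0}$, and $e_{\si_0}(U^{\si_0})\neq0$. Hence $\mc A_{\si_0}\phi_n^{\si_0}=0$.

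The cusps are dense in $I'$. By continuity $\mc A_\si\phi_n^\si$ vanishes on $I'$, and therefore on $\Pi$.
\end{proof}

\section{The conformal measure and proof of Theorem \ref{thm:main}}\label{sec:measure}

We return to a real phase, say $\si=0$. With $\nu$ as in (\ref{eq:RPF}), define a measure $\mu$ on $W^+\cup W^-$ by
$$\int F\,d\mu:=\int\sum_{k\ge0}|(E^k)'(w)|^s\sum_y\frac{F(y)}{|\mc E'(y)|^s}\,d\nu(w),$$
where $y$ runs over $\mc E^{-1}(\{E^k(w),\ol{E^k(w)}\}+\Z)$. The integrand is the sum of $\om F(y)$ over all triples, evaluated on the diagonal. So $\mu$ is nonzero, periodic and symmetric, and, as in (\ref{eq:mass}), discs of radius $1$ have bounded mass. By (\ref{eq:deck}), for every cusp and every Borel set $X$ in the domain of $\Theta$,
\begin{equation}\label{eq:conf}
\mu(\Theta(X))=\int_X|\Theta'|^s\,d\mu.
\end{equation}
In particular the support of $\mu$ contains every cusp, and hence all of $\partial W^+$.

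\begin{lem}\label{lem:moments}
For all integers $l\ge0$ and $n\ge1$ we have
\begin{equation}\label{eq:moments}
\int_{W^+/\Z}(\im y)^l\,e^{2\pi iny}\,d\mu(y)=0.
\end{equation}
\end{lem}

\begin{proof}
{\em Step 1.} For $l=0$ the integral equals $\nu(\phi_n^0)$. The operator $\mc A_0$ is a nonzero multiple of $v\mapsto\nu(v)v_*$. So this case is Proposition \ref{prop:vanish}.

For integers $p\ge l+3$ and $t\in\Sigma$ put
$$F^\pm_{l,p}(t):=\int_{W^\pm}\frac{(\im y)^l}{(y-t)^p}\,d\mu(y),\qquad F_{l,p}:=F^+_{l,p}+F^-_{l,p}.$$
These functions are holomorphic and periodic. On $\R$, the function $F^+_{l,p}$ has only negative frequencies, and $F^-_{l,p}=(-1)^l\ol{F^+_{l,p}}$. By (\ref{eq:fourier}), for fixed $l$ and $p$ the following are equivalent: (\ref{eq:moments}) holds for all $n$; $F^+_{l,p}=0$ on $\Sigma$; $F_{l,p}=0$ on $\R$.

{\em Step 2.} Let $l\ge1$, and assume (\ref{eq:moments}) for all smaller exponents. Take $p=l+5$, any cusp, and $t\in\R$. We have $F^+_{0,p}(\Theta(t_N))=0$. By (\ref{eq:BN}), the part of this integral outside $\Theta(B_N)$ is $O(N^p)$. So (\ref{eq:conf}) gives
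\begin{equation}\label{eq:local}
\int_{B_N}\Big|\frac{\Theta'(y)}{\Theta'(t_N)}\Big|^s\Big(\frac{\Theta'(t_N)}{\Theta(y)-\Theta(t_N)}\Big)^pd\mu(y)=O(N^{2s-p})=O(N^{-l-1}).
\end{equation}

The integrand has the form $(y-t_N)^{-p}\rho_1(y)\rho_2(\ol y)$, where $\rho_2=(\Theta^{*\prime}/\Theta^{*\prime}(t_N))^{s/2}$. The functions $\rho_1$, $\rho_2$ are holomorphic and uniformly bounded on $B(t_N,3N/4)$, and they equal $1$ at $t_N$. Moreover $\rho_2(t_N+Nz)\to(1-z)^{-s}$, so
$$N^l\rho_2^{(l)}(t_N)\to s(s+1)\cdots(s+l-1)\neq0.$$

Expand both functions at $t_N$, and substitute $\ol y-t_N=(y-t_N)-2i\im y$. On $B_N$ we get
$$\rho_1(y)\rho_2(\ol y)=\sum_{j+m\le l}C_{j,m}(y-t_N)^j(\im y)^m+O\big(N^{-l-1}|y-t_N|^{l+1}\big),$$
where $C_{j,m}=O(N^{-j-m})$ and $C_{0,l}=(-2i)^l\rho_2^{(l)}(t_N)/l!$. The remainder contributes $O(N^{-l-1})$ to (\ref{eq:local}). In the other terms we may integrate over the whole plane, with an error $O(N^{2-p})$. By periodicity we obtain
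$$\sum_{j+m\le l}C_{j,m}\,F_{m,p-j}(t)=O(N^{-l-1}).$$
The terms with $m<l$ vanish by the inductive assumption. Multiplying by $N^l$ and letting $N\to\infty$, we get $F_{l,p}(t)=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
By Proposition \ref{prop:limit}, we only have to exclude the case of constant $H$. In that case Lemma \ref{lem:moments} holds.

Fix $n\ge1$, and project the measure $e^{2\pi iny}d\mu(y)$ from $W^+/\Z$ to $\R$ by the map $\im$. The projection has exponentially decreasing tails and all its moments vanish, so it is zero. Thus
$$\int_{W^+/\Z}F(\im y)\,e^{2\pi in\re y}\,d\mu(y)=0$$
for every continuous $F$ with compact support. By conjugation the same holds for $n\le-1$. Hence $\mu|_{W^+}$ is invariant under all real translations.

Its support contains $\si_*$, and so it contains the line $\im y=y_0$. This line then lies in the closure of $W^+$, and it does not meet $W^+$. So it is contained in $\partial W^+$, which has no rectifiable subarcs. This contradiction finishes the proof.
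\end{proof}

\section{The function $\Omega$ and proof of Theorem \ref{thm:omega}}\label{sec:omega}

Put $\rho=2h-1\in(1,2)$ and
$$P(z):=\frac{\sinh(z/2)}{z/2}=\prod_{k\ge1}\Big(1+\frac{z^2}{4\pi^2k^2}\Big).$$
For $|\alpha|<\pi/2$ we define
$$F(\alpha):=\int_0^\infty\big(|P(e^{i\alpha}t)|^{-2h}-1\big)\,t^{-2h}\,dt.$$

\begin{lem}\label{lem:F}
We have $\Omega(\tan\alpha)=2^h(2-1/h)F(\alpha)$ and $F''+\rho^2F>0$.
\end{lem}

\begin{proof}
Let $\vartheta=\tan\alpha$ and $x=t\cos\alpha$. Then $\cosh x-\cos\vartheta x=\frac12t^2|P(e^{i\alpha}t)|^2$. With $G(t)=|tP(e^{i\alpha}t)|^{-2h}$, the definition of $\Omega$ becomes
$$\Omega(\vartheta)=2^h\int_0^\infty\Big(2G+\frac thG'\Big)dt.$$
The integrand does not change if we replace $G$ by $G-t^{-2h}$. Integration by parts then gives the first statement. The boundary terms vanish because $1<h<3/2$.

For $\re z>0$ we have
$$\int_0^\infty\big(|P(zt)|^{-2h}-1\big)\,t^{-2h}\,dt=|z|^\rho F(\arg z).$$
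The Laplacian of $|P(zt)|^{-2h}$ in $z$ is $4h^2t^2|P'(zt)|^2|P(zt)|^{-2h-2}$. The first two derivatives in $z$ are $O(t^2)$ at $t=0$ and decay exponentially at infinity, so we may differentiate under the integral. Hence the left-hand side has positive Laplacian. The Laplacian of the right-hand side is $|z|^{\rho-2}(F''+\rho^2F)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:omega}}]
{\em Step 1.} If $|\alpha|\le\pi/4$, then every factor of $P(e^{i\alpha}t)$ has modulus greater than $1$. So $F(\alpha)<0$.

Next, we have $\int_0^\infty t^{-2h}\log(1+z^2t^2)\,dt=Cz^\rho$ with $C>0$. This holds for $z>0$ by scaling, and for $\re z>0$ by analytic continuation. The inequality $e^x-1>x$, $x\neq0$, gives
$$F(\alpha)>-2h\int_0^\infty t^{-2h}\log|P(e^{i\alpha}t)|\,dt=-2hC\cos(\rho\alpha)\sum_{k\ge1}(2\pi k)^{-\rho}.$$
Thus $F(\pi/(2\rho))>0$, and the first positive zero $\alpha_0$ of $F$ lies in $(\pi/4,\pi/(2\rho))$.

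{\em Step 2.} The function $F$ is even, and Lemma \ref{lem:F} gives $F''>0$ on $[0,\alpha_0]$. So $F'>0$ on $(0,\alpha_0]$. For $\alpha_0<\alpha<\pi/2$ we have $\rho(\alpha-\alpha_0)<\pi/2$. Hence
$$F'(\alpha)=F'(\alpha_0)\cos\rho(\alpha-\alpha_0)+\int_{\alpha_0}^\alpha(F''+\rho^2F)(t)\cos\rho(\alpha-t)\,dt>0.$$

{\em Step 3.} Let $\alpha\to\pi/2$. The integral over $(0,1)$ in the definition of $F$ stays bounded. For $t>1$, the function $|tP(e^{i\alpha}t)|^{-2h}$ tends to $|2\sin(t/2)|^{-2h}$, which is not integrable. By Fatou's lemma $F(\alpha)\to+\infty$. The theorem now follows from Lemma \ref{lem:F}, with $\vartheta_0=\tan\alpha_0$.
\end{proof}

\end{document}
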